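# The truncation problem for long-range percolation with an arbitrary kernel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that supercritical long-range percolation on $\mathbb Z^d$, $d\ge2$, still percolates when all sufficiently long edges are deleted. This holds for every irreducible kernel, with no assumption on decay, regularity or lattice symmetry. The result follows from a finite-size criterion that holds on every bounded-degree graph with a polynomial isoperimetric inequality. The proof loosely resembles the multi-level tree-packing approach to network unreliability of Cen, Li and Panigrahi.

## 1. Introduction

A *kernel* on $\mathbb Z^d$ is a function $J:\mathbb Z^d\setminus\{0\}\to[0,\infty)$ with $J(x)=J(-x)$. It is *irreducible* if its support generates $\mathbb Z^d$. In long-range percolation at parameter $\beta>0$, each pair $\{x,y\}$ is open independently with probability $1-e^{-\beta J(x-y)}$. Let $\theta(\beta,J)$ be the probability that the origin lies in an infinite cluster, and put
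$$\beta_c(J)=\inf\{\beta>0:\theta(\beta,J)>0\},\qquad J^N(x)=J(x)\mathbf 1\{|x|\le N\}.$$

The *truncation problem* asks whether $\beta_c(J^N)\to\beta_c(J)$. It is the long-range analogue of the Grimmett–Marstrand theorem [12]. In dimension one $\beta_c(J^N)=\infty$, so the question concerns $d\ge2$.

### Previous results

For summable kernels we have $\beta_c>0$. Here a positive answer was known under assumptions on the decay of $J$, generally together with lattice symmetries:

- Meester and Steif [16] treated exponentially decaying kernels.
- Berger [6] treated kernels decaying like $|x|^{-s}$ with $d<s<2d$. Moreno Alonso and Komjáthy [17] studied this range on transitive graphs of polynomial growth.
- Bäumler [3] treated kernels with $J(x)=O(|x|^{-2d})$.

These results need a pointwise upper or lower bound on $J$. The kernel supported on the axes with $J(\pm ne_i)=n^{-3/2}$, for example, satisfies none of these bounds.

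For non-summable kernels we have $\beta_c=0$. This case goes back to Sidoravicius, Surgailis and Vares [18]. Bäumler [4] settled it for reflection-symmetric kernels in $d\ge3$. Hartarsky, Severo and Teixeira [13] recently proved that a strong enough weighted isoperimetric inequality forces percolation, which also covers $d=2$. Their criterion needs all cuts to have large weight, so it does not reach a positive critical point.

To my knowledge, the problem for general summable kernels has remained open.

### New results

**Theorem 1.** *Let $d\ge2$ and let $J$ be any irreducible kernel on $\mathbb Z^d$.*

*(a) $\beta_c(J^N)\to\beta_c(J)$. Moreover, $\theta(\beta,J^N)\to\theta(\beta,J)$ for every $\beta\ne\beta_c(J)$.*

*(b) If kernels $J_n$ converge pointwise to $J$, then $\limsup_n\beta_c(J_n)\le\beta_c(J)$. If $J$ is summable and $J_n\to J$ in $\ell^1$, then $\beta_c(J_n)\to\beta_c(J)$.*

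*(c) More generally, let $G$ be a connected, locally finite graph of superlinear growth, with a transitive group $\Gamma$ of automorphisms. Let $J$ be a $\Gamma$-invariant function from pairs of vertices to $[0,\infty)$ that is positive on the edges of $G$. Then $\beta_c(J^N)\to\beta_c(J)$, where truncation is by graph distance.*

Theorem 1 follows from a statement that assumes no symmetry. Fix constants $\Delta\ge2$, $a,c>0$ and $\alpha\in(0,1]$.

**Setting.** $G=(V,E)$ is a countably infinite graph of maximum degree at most $\Delta$. Its edge boundaries satisfy
$$|\partial S|\ge c|S|^\alpha\quad\text{for all finite }S\subset V.\tag{1}$$
Every pair of distinct vertices has a weight $w_{xy}=w_{yx}\ge0$. We require $w_{xy}\ge a$ for $xy\in E$, and $\sum_yw_{xy}<\infty$ for each $x$. No uniform bound on these sums is assumed.

Under $\mathbb P_t$, each pair is open independently with probability $1-e^{-tw_{xy}}$. We write $C(S)$ for the union of the open clusters that meet $S$. An *$r$-seed* is a set of at most $r$ vertices that is connected in $G$.

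**Theorem 2 (finite-size criterion).** *For every $\varepsilon\in(0,1]$ and integer $r\ge1$ there is $K_*=K_*(\varepsilon,r,\Delta,a,c,\alpha)$ with the following property. Let $K\ge K_*$, and suppose that every vertex lies in an $r$-seed $B$ with*
$$\mathbb P_1(|C(B)|<K)\le e^{-52/\varepsilon}.$$
*Then every finite nonempty $S\subset V$ satisfies*
$$\mathbb P_{1+\varepsilon}(|C(S)|<\infty)\le\mathbb P_1(|C(S)|<K)+\exp(-K^{\alpha/4}).$$

The threshold $K_*$ does not depend on the range of $w$, which is why the criterion applies to truncation.

### Method and credit

Cen, Li and Panigrahi [7] control the probability that a network disconnects through Thorup's ideal tree packing [19]. The capacity of each edge is shared among trees according to its load. Cut values are compared with the number of parts of a contracted graph, and the packing is organised in geometric levels.

Our argument loosely resembles this scheme, although we invoke no theorem of [7]. Near $\beta_c$ many vertices lie in small clusters, so we pack small trees in place of spanning trees, and let the percolation itself extend them. Each tree that opens is likely to merge two parts in a contraction process like that of Karger and Stein [14]. Tracking the number of parts gives a disconnection bound that is exponential in the minimum cut (Lemma 3). We then use infinitely many levels, with growing trees and summable total load.

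Seeds and sprinkling come from [12]. Lemma 3 is a quantitative, weighted, finite-cluster counterpart of the supercritical sharpness estimate of Diskin, Easo, Radhakrishnan, Sudakov and Tassion [9]. The idea of locating places that are well connected to both of two sets is taken from [9, 11]. Multi-scale sprinkling with ghost fields appears in Easo and Hutchcroft's proof of locality for transitive graphs [10].

## 2. Notation

In Sections 2–5 we work in the setting above, and $S$ is always finite and nonempty. Define the minimum cut
$$\lambda(S)=\min\{|\partial R|:S\subset R\subset V,\ R\text{ finite}\}.$$
By (1), $\lambda(S)\ge c|S|^\alpha$. For real $K,M>0$ put
$$q_t(S,K)=\mathbb P_t(|C(S)|<K),\qquad L_t(S,M)=\mathbb E_t\big[e^{-|C(S)|/M}\big].$$
Both quantities are nonincreasing in $t$. If each vertex is *marked* independently with probability $1-e^{-1/M}$, then $L_t(S,M)$ is the probability that $C(S)$ contains no mark.

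Directly from the definitions,
$$q_t(S,K)\le e^{K/M}L_t(S,M),\qquad L_t(S,M)\le q_t(S,K)+e^{-K/M}.\tag{2}$$
Jensen's inequality gives
$$L_t(S,M')\le L_t(S,M)^{M/M'}\quad\text{for }M'\ge M.\tag{3}$$
For nonnegative random variables $W,H$ and $0<\delta\le t\le2$, we also have
$$\mathbb E\,e^{-\delta W-H}\le\big(\mathbb E\,e^{-tW-H}\big)^{\delta/2}.\tag{4}$$
To see this, note that $e^{-\delta W-H}\le(e^{-tW-H})^{\delta/t}$, apply Jensen's inequality, and use $\delta/t\ge\delta/2$.

The union of independent samples of $\mathbb P_t$ and $\mathbb P_\delta$ has law $\mathbb P_{t+\delta}$. Finally, set
$$\sigma(r,\delta)=\big(1-\exp(-\delta a\Delta^{-r-1})\big)^{2r}.$$

## 3. Tree packing and contraction

**Lemma 3.** *Let $1\le t\le2$, $0<\delta\le1$ and $M>0$. Suppose that every vertex $x$ lies in an $r$-seed $B_x$ with $L_t(B_x,M)\le e^{-12/\delta}$. Then, for every $S$,*
$$L_{t+2\delta}(S,M)\le\exp\big(-\sigma(r,\delta)\lambda(S)/4\big).$$

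*Proof.* Write $\sigma=\sigma(r,\delta)$ and $\lambda=\lambda(S)$.

**Step 1: a fractional tree packing.** For each edge $e=xy\in E$, the set $B_x\cup B_y$ is connected in $G$. Fix a spanning tree $T_e\subset E$ of this set. It has fewer than $2r$ edges.

Each $f\in E$ belongs to at most $D=\Delta^{r+1}$ of these trees. Indeed, fix an endpoint $v$ of $f$. If $f\in T_{xy}$, then $x$ or $y$ is within distance $r-1$ of $v$. There are at most $\Delta^r$ such vertices, and each has at most $\Delta$ incident edges.

Give each tree a $1/D$ share of each of its edges. That is, let $\zeta_e$ contain each $f\in T_e$ with probability $1-e^{-\delta w_f/D}$, independently over all pairs $(e,f)$. Call $e$ *active* if $\zeta_e=T_e$. The edges of $G$ are then active independently, each with probability at least $\sigma$. Since every load is at most one, $\zeta=\bigcup_e\zeta_e$ is stochastically dominated by $\mathbb P_\delta$.

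Independently, sample $\omega\sim\mathbb P_t$ and $\xi\sim\mathbb P_\delta$. Add a ghost vertex $g$, and put each pair $\{v,g\}$ into $\xi$ independently with probability $1-e^{-1/M}$. For the rest of this proof, a pair is *open* if it belongs to $\omega\cup\xi\cup\zeta$.

Fix a finite set $\Lambda$ with $S\subset\Lambda\subset V$, and let $Z=\{g\}\cup(V\setminus\Lambda)$. By stochastic domination,
$$\mathbb E_{t+2\delta}\big[e^{-|C(S)|/M}\mathbf 1\{C(S)\subset\Lambda\}\big]\le\mathbb P(\text{no open path joins }S\text{ to }Z).\tag{5}$$
The left side increases to $L_{t+2\delta}(S,M)$ as $\Lambda\uparrow V$. It therefore suffices to bound the right side by $e^{-\sigma\lambda/4}$.

**Step 2: the state of the process.** We maintain a partition of $V\cup\{g\}$ into an *unexplored set* $U\subset\Lambda$ and finitely many *parts*. Initially the parts are $S$ and $Z$, and $U=\Lambda\setminus S$. Each round *tests* one new edge of $G$. The process stops when $S$ and $Z$ lie in the same part.

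Two invariants will hold.

- **(I)** Each part is connected by open pairs, when $S$ and $Z$ are each regarded as a single vertex.
- **(II)** The following variables have not been examined: $\omega$ on pairs inside $U$; $\xi$ on pairs with at least one endpoint in $U$; and $\zeta_e$ for untested edges $e$.

Given the history, the variables in (II) are thus independent and have their original laws. By (I), if the process stops, then an open path joins $S$ to $Z$.

**Step 3: choosing an edge.** Suppose that the process has not stopped and that fewer than $\lambda$ edges have been tested. In this step, $\mathbb P$ and $\mathbb E$ without subscripts are conditional on the history.

Let $X$ be the part containing $S$, and let $Y$ be the union of all the other parts. Thus $Z\subset Y$. For $x\in V$, let $C_x$ be the set of vertices joined to $B_x\cap U$ by $\omega$-paths inside $U$. Define the event
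$$\mathcal X_x=\{B_x\cap X\ne\emptyset\}\cup\{\text{some pair of }\xi\text{ joins }C_x\text{ to }X\}.$$
Define $\mathcal Y_x$ in the same way, with $Y$ in place of $X$. Both are increasing events in the unexamined variables of $\omega$ and $\xi$.

We claim that
$$\mathbb P(\mathcal X_x^c\cap\mathcal Y_x^c)\le e^{-6}.\tag{6}$$
If $B_x\not\subset U$, then $B_x$ meets $X$ or $Y$, and the probability is zero. Otherwise, let $W$ be the total weight of the pairs between $C_x$ and $V\setminus U$. Then
$$\mathbb P(\mathcal X_x^c\cap\mathcal Y_x^c)=\mathbb E\,e^{-\delta W-|C_x|/M}.$$
In a fresh sample of $\mathbb P_t$, the set $C(B_x)$ stays inside $U$ exactly when all pairs from the clusters of $B_x$ within $U$ to $V\setminus U$ are closed. Hence
$$\mathbb E\,e^{-tW-|C_x|/M}=\mathbb E_t\big[e^{-|C(B_x)|/M}\mathbf 1\{C(B_x)\subset U\}\big]\le L_t(B_x,M)\le e^{-12/\delta}.$$
Now (4) gives (6).

By Harris's inequality and (6),
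$$\mathbb P(\mathcal X_x^c)\,\mathbb P(\mathcal Y_x^c)\le e^{-6}\quad\text{for all }x\in V.\tag{7}$$
Let
$$R=\{x\in\Lambda:\mathbb P(\mathcal X_x^c)\le e^{-3}\}.$$
This set is finite. It contains $S$, because $x\in B_x\cap X$ for $x\in S$.

Every $y\in V\setminus R$ satisfies $\mathbb P(\mathcal Y_y^c)\le e^{-3}$. For $y\in\Lambda$ this follows from (7). For $y\notin\Lambda$ it holds because $y\in B_y\cap Y$.

Since $|\partial R|\ge\lambda$, there is an untested edge $e=xy$ with $x\in R$ and $y\notin R$. Choose the first such edge in a fixed enumeration of $E$. It is determined by the history, and it satisfies
$$\mathbb P(\mathcal X_x\cap\mathcal Y_y)\ge1-2e^{-3}.\tag{8}$$

**Step 4: testing the edge.** Examine $\zeta_e$. If $e$ is not active, the round ends.

If $e$ is active, do the following.

1. Reveal $Q=C_x\cup C_y$ by examining $\omega$ on the pairs inside $U$ that have an endpoint in $Q$.
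2. Examine $\xi$ on the pairs between $Q$ and $X\cup Y$.
3. Form one new part as the union of $Q$, all parts that meet $B_x\cup B_y$, and all parts joined to $Q$ by a pair of $\xi$.
4. Replace $U$ by $U\setminus Q$.

The new part contains the open tree $T_e$, and everything else in it is connected to that tree. So (I) is preserved. Every newly examined pair of $\omega$ has an endpoint outside the new $U$, and every newly examined pair of $\xi$ has both endpoints outside it. So (II) is preserved.

**Step 5: counting parts.** Let $k$ be the number of parts. If $e$ is not active, then $k$ is unchanged. If $e$ is active, then $k$ increases by at most one. If in addition $\mathcal X_x\cap\mathcal Y_y$ occurs, then the new part absorbs $X$ and at least one other part, so $k$ decreases by at least one.

The activity of $e$ is independent of the history and of $(\omega,\xi)$. By (8), given the history and that $e$ is active, the expected factor by which $2^k$ changes is at most
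$$\tfrac12+2\cdot2e^{-3}<\tfrac34.$$

Let $\Phi_i$ equal $2^k$ after $i$ rounds if the process has not stopped, and $0$ otherwise. We have shown that
$$\mathbb E\,\Phi_{i+1}\le(1-\sigma/4)\,\mathbb E\,\Phi_i\qquad(0\le i<\lambda).$$
Also $\Phi_0=4$, and $\Phi_i\ge4$ as long as the process has not stopped. The probability that it has not stopped after $\lambda$ rounds is therefore at most $(1-\sigma/4)^\lambda\le e^{-\sigma\lambda/4}$. This bounds the right side of (5). ∎

## 4. One level

Lemma 3 lets us increase the cluster size by a power, at a very small cost in probability.

**Proposition 4.** *Let $t\ge1$ and $\delta>0$ satisfy $t+3\delta\le2$, and let $K'\ge K\ge1$. Suppose that every vertex lies in an $r$-seed $B$ with $q_t(B,K)\le e^{-13/\delta}$. Write $\sigma=\sigma(r,\delta)$. Then, for every $S$,*
$$q_{t+2\delta}(S,K)\le\exp\Big(\frac{13}{\delta}-\frac{c\sigma|S|^\alpha}{4}\Big),\tag{9}$$
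$$q_{t+3\delta}(S,K')\le q_t(S,K)+\exp\Big(1-\frac{c\sigma\delta^2K^{1+\alpha}}{104\,K'}\Big).\tag{10}$$

*Proof.* Put $M=\delta K/13$ and $u=t+2\delta$. By (2), each of the given seeds satisfies
$$L_t(B,M)\le2e^{-13/\delta}\le e^{-12/\delta}.$$
Lemma 3 therefore gives
$$L_u(A,M)\le\exp(-c\sigma|A|^\alpha/4)\quad\text{for all finite nonempty }A.\tag{11}$$
Together with (2), this proves (9).

For (10), take independent samples $\omega\sim\mathbb P_u$ and $\xi\sim\mathbb P_\delta$. Let $C$ and $C'$ be the sets $C(S)$ in $\omega$ and in $\omega\cup\xi$, respectively. We have $\mathbb P(|C|<K)\le q_t(S,K)$, and if $C$ is infinite then so is $C'$. It remains to bound $\mathbb P(|C'|<K'\mid C=A)$ for finite sets $A$ with $|A|\ge K$.

Mark each vertex independently with probability $1-e^{-1/K'}$. Consider the clusters of $\omega$ restricted to $V\setminus A$. Let $W$ be the total weight of the pairs between $A$ and those clusters that contain a mark. The clusters of $A$ contain no mark exactly when $A$ has no mark and all these pairs are closed. Thus
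$$L_u(A,K')=\mathbb E\,e^{-uW-|A|/K'}.$$

The event $\{C=A\}$ depends only on pairs that meet $A$, so it is independent of $W$ and the marks. On this event, $C'$ can avoid the marks only if $A$ has no mark and none of the pairs counted in $W$ lies in $\xi$. Using (4) and then (3), we get
$$\mathbb E\big[e^{-|C'|/K'}\,\big|\,C=A\big]\le\mathbb E\,e^{-\delta W-|A|/K'}\le L_u(A,K')^{\delta/2}\le L_u(A,M)^{\delta M/(2K')}.$$
By (11) and $|A|\ge K$, the right side is at most $\exp\big(-c\sigma\delta^2K^{1+\alpha}/(104K')\big)$. Since $\mathbf 1\{|C'|<K'\}\le e^{1-|C'|/K'}$, inequality (10) follows. ∎

## 5. Proof of Theorem 2

Put $\gamma=\alpha/8$ and $t_0=1+\varepsilon/2$. Apply (9) with $t=1$ and $\delta=\varepsilon/4$. Since $\gamma<\alpha$, there is $r_*=r_*(\varepsilon,r,\Delta,a,c,\alpha)$ such that
$$q_{t_0}(S,K)\le\exp(-|S|^\gamma)\quad\text{whenever }|S|\ge r_*.\tag{12}$$
Note that $r_*$ does not depend on $K$.

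**The levels.** Set $K_0=K$, and for $\ell\ge0$ define
$$K_{\ell+1}=K_\ell^{1+\alpha/4},\qquad r_\ell=\big\lceil(\log K_\ell)^{1/3}\big\rceil,\qquad\delta_\ell=26\,r_\ell^{-\gamma},\qquad t_{\ell+1}=t_\ell+3\delta_\ell.$$
Choose $K_*$ so that the following hold for all $K\ge K_*$:

- **(A)** $r_0\ge r_*$.
- **(B)** $3\sum_\ell\delta_\ell\le\varepsilon/2$.
- **(C)** $\sum_\ell\exp(-K_\ell^{\alpha/4})\le1$.
- **(D)** $c\,\sigma(r_\ell,\delta_\ell)\,\delta_\ell^2K_\ell^{3\alpha/4}/104\ge1+2K_\ell^{\alpha/4}$ for every $\ell$.

Conditions (A) and (C) clearly hold for large $K$. Condition (B) holds for large $K$ because
$$\delta_\ell\le26(\log K)^{-\gamma/3}(1+\alpha/4)^{-\ell\gamma/3}.$$
Condition (D) holds for large $K$ because
$$\log\frac1{\sigma(r_\ell,\delta_\ell)\,\delta_\ell^2}=O(r_\ell^2)=O\big((\log K_\ell)^{2/3}\big),$$
with implied constants depending only on $\Delta$ and $a$. By (B), $t_\ell\le1+\varepsilon\le2$ for all $\ell$.

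**The induction.** We prove that, for every $\ell\ge0$ and every $S$,
$$q_{t_{\ell+1}}(S,K_{\ell+1})\le q_{t_\ell}(S,K_\ell)+\exp(-2K_\ell^{\alpha/4}).\tag{13}$$
Assume that (13) holds for all indices $i<\ell$. We first check that seeds of size $r_\ell$ are reliable enough for level $\ell$.

Let $B$ be any set of exactly $r_\ell$ vertices, and write $b_i=q_{t_i}(B,K_i)$. By (12) and (A), $b_0\le\exp(-r_\ell^\gamma)$. For each $i<\ell$ we claim that
$$b_{i+1}\le b_i+\exp(-r_\ell^\gamma)\exp(-K_i^{\alpha/4}).\tag{14}$$
If $K_{i+1}\le r_\ell$, then $b_{i+1}=0$, because $C(B)\supset B$. Otherwise $r_\ell<K_{i+1}\le K_i^2$, so $r_\ell^\gamma\le K_i^{\alpha/4}$, and (14) follows from (13) at index $i$.

Summing (14) and using (C), we obtain
$$q_{t_\ell}(B,K_\ell)\le2\exp(-r_\ell^\gamma)=2e^{-26/\delta_\ell}\le e^{-13/\delta_\ell}.$$

By (1), every component of $G$ is infinite, so every vertex lies in a connected set of exactly $r_\ell$ vertices. Proposition 4 therefore applies with parameters $t_\ell,\delta_\ell,r_\ell,K_\ell,K_{\ell+1}$. Since $K_\ell^{1+\alpha}/K_{\ell+1}=K_\ell^{3\alpha/4}$, inequality (10) and condition (D) give (13) at index $\ell$.

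**Conclusion.** Sum (13), and use (C) and monotonicity in $t$. For every $\ell$ this gives
$$q_{1+\varepsilon}(S,K_\ell)\le q_{t_0}(S,K)+\sum_{i\ge0}\exp(-2K_i^{\alpha/4})\le q_1(S,K)+\exp(-K^{\alpha/4}).$$
Letting $\ell\to\infty$ proves the theorem. ∎

## 6. Proof of Theorem 1

**The base graph.** On $\mathbb Z^d$, choose a finite symmetric generating set inside the support of $J$, and let $G$ be its Cayley graph. Since $d\ge2$, there are two linearly independent generators $u,v$. The map $x\mapsto(x+\mathbb Zu,\ x+\mathbb Zv)$ is injective. Hence a finite set $S$ meets at least $|S|^{1/2}$ cosets of $\mathbb Zu$, or at least that many cosets of $\mathbb Zv$. Each such coset contains an edge of $\partial S$. So (1) holds with $c=1$ and $\alpha=1/2$.

In part (c) we use the given graph $G$. A connected, locally finite, transitive graph of superlinear growth has at least quadratic growth, and therefore satisfies (1) with $\alpha=1/2$ and some $c>0$. These are standard facts; see [20], [8] and [15].

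In both cases $G$ is connected and $J$ takes finitely many values on its edges, all positive. Fix an origin $o$.

**Claim.** *Let $J_n$ be invariant kernels that converge pointwise to $J$, and let $\beta_c(J)<\beta'<\beta$. Then*
$$\liminf_n\theta(\beta,J_n)\ge\theta(\beta',J)>0.\tag{15}$$

*Proof.* Choose $\varepsilon\in(0,1]$ with $(1+\varepsilon)\beta'\le\beta$. Put $\eta=e^{-52/\varepsilon}$ and $a=\frac12\beta'\min_{E(G)}J$.

By Kolmogorov's zero–one law, percolation with weights $\beta'J$ has an infinite cluster almost surely. So some ball $B$ of $G$ centred at $o$ meets an infinite cluster with probability greater than $1-\eta$. Put $r=|B|$. Fix $\tau>0$ and any $K\ge K_*(\varepsilon,r,\Delta,a,c,1/2)$.

The events $\{|C(B)|\ge K\}$ and $\{|C(o)|\ge K\}$ are witnessed by finitely many open pairs whenever they occur. Hence, for $N$ large enough, the weights $\beta'J^N$ satisfy
$$\mathbb P(|C(B)|<K)<\eta,\qquad\mathbb P(|C(o)|\ge K)>\theta(\beta',J)-\tau.\tag{16}$$
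Take $N$ also at least the length of every edge of $G$.

For kernels of range $N$, both events in (16) depend on a fixed finite set of pairs. So for all large $n$, the weights $w=\beta'J_n^N$ also satisfy (16), and they are at least $a$ on $E(G)$. By invariance, the translates of $B$ supply the seeds required in Theorem 2. Since $(1+\varepsilon)w\le\beta J_n$, that theorem gives
$$\theta(\beta,J_n)\ge\theta(\beta',J)-\tau-\exp(-K^{1/8})$$
for all large $n$. Letting $\tau\to0$ and $K\to\infty$ proves (15). ∎

**Critical points.** The claim gives $\limsup_n\beta_c(J_n)\le\beta_c(J)$, which is the first assertion of (b). Apply this to the truncations of $J$, which satisfy $\beta_c(J^N)\ge\beta_c(J)$. This proves (c) and the first assertion of (a).

**Densities.** For $\beta<\beta_c(J)$, all the densities in (a) vanish. Let $\beta>\beta_c(J)$. Since $\theta(\beta,J^N)\le\theta(\beta,J)$, by (15) it suffices to show that $\theta(\cdot,J)$ is left-continuous at $\beta$.

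If $J$ is not summable, then $\theta(\cdot,J)\equiv1$. Otherwise we use the argument of van den Berg and Keane [5]. Irreducible long-range percolation on $\mathbb Z^d$ has at most one infinite cluster almost surely [2]. Couple all parameters monotonically, and fix $\beta_1\in(\beta_c,\beta)$. If $o$ percolates at $\beta$, uniqueness gives a finite $\beta$-open path from $o$ to the infinite $\beta_1$-cluster. Almost surely this path is already open at some parameter below $\beta$, so $o$ percolates at some parameter below $\beta$. This proves left-continuity and completes (a).

**Continuity in $\ell^1$.** Let $J$ be summable, let $J_n\to J$ in $\ell^1$, and let $\beta<\beta_c(J)$. By subcritical sharpness [1], the mean cluster size $\chi$ for the weights $\beta J$ is finite.

Percolation with weights $\beta J_n$ is dominated by the union of percolation with weights $\beta J$ and independent extra edges with weights $\beta|J_n-J|$. Split a self-avoiding open path at the extra edges it uses, and apply the BK inequality. This bounds the mean cluster size of the union by
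$$\sum_{k\ge0}\chi\,\big(\beta\chi\|J_n-J\|_1\big)^k,$$
which is finite for large $n$. Hence $\liminf_n\beta_c(J_n)\ge\beta_c(J)$, which completes (b). ∎
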